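# SIMULTANEOUS QUADRATIC TWISTS OF POSITIVE RANK

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that any two elliptic curves over $\mathbf Q$ have infinitely many simultaneous quadratic twists of positive rank, and that the rational points on the Kummer surface of their product are Zariski dense.

## 1. INTRODUCTION

In this paper we settle the remaining cases of the question of whether two elliptic curves over $\mathbf Q$ can be given positive rank by the same quadratic twist.

Fix separable monic cubics $f_1,f_2\in\mathbf Q[x]$. Write $E_i$ for the curve $y^2=f_i(x)$ and $E_i^{(D)}$ for its twist $Dy^2=f_i(x)$. The Kummer surface of $E_1\times E_2$ has the affine model
$$X:\quad z^2=f_1(x_1)f_2(x_2).$$

In 1993, Kuwata and Wang [14] used a rational curve on $X$ to find infinitely many $D$ for which both twists have positive rank. Their curve degenerates when both $j$-invariants are $0$ or both are $1728$. Wong [26] states the result whenever the $j$-invariants are not both $0$, and leaves that case open. Later work [2] still treats both cases as exceptions, so we prove both. The recent proof of Goldfeld's conjecture [20] supplies $D$ when the two root numbers can be made $-1$ together, but this is not always possible (Example 2).

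We argue by descent on a suitably chosen fiber of a genus one fibration of $X$. When $j=0$ a second descent is needed. It is governed by Frobenius elements in a non-abelian field, and we prove an analytic result (Proposition 7) that allows us to prescribe them. To pass from Selmer groups to points we quote the converse theorem of the recent preprint [19], stated below as Theorem 3.

The following theorem is proved in §§2–6.

**Theorem 1.** *Let $E_1$ and $E_2$ be any elliptic curves over $\mathbf Q$. Then:*

(a) *there are infinitely many squarefree $D$ such that $E_1^{(D)}(\mathbf Q)$ and $E_2^{(D)}(\mathbf Q)$ both have positive rank,*

(b) *$X(\mathbf Q)$ is Zariski dense in $X$.*

**Example 2.** Take $f_1=x^3+5$ and $E_2=E_1^{(-23)}$. The product of the root numbers of $E_1^{(D)}$ and $E_2^{(D)}$ is the root number of $E_1^{(D)}$ over $\mathbf Q(\sqrt{-23})$. The primes $2$ and $3$ split in this field, $-1$ and $-3$ are squares at the inert primes, and the reduction above $23$ is good. So the product is $-1$ for every $D$. Thus neither Goldfeld's conjecture nor the parity conjecture gives Theorem 1 for this pair.

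The strategy of making a torsor soluble by shrinking a Selmer group is due to Swinnerton-Dyer [23], and Harpaz [10] added a second descent to it. Colliot-Thélène and Skorobogatov [4] have recently made several of its applications unconditional. For governing fields of Cassels–Tate pairings see Smith [22]. Simultaneous prime values of linear forms and a quadratic form have been studied by Green and Sawhney [6], whose use of Gowers norms we follow, and by Achenjang and Woo [1].

## 2. Relating twists to points on $X$

Call $E_1$ and $E_2$ *linked* if $E_1^{(D)}(\mathbf Q)$ and $E_2^{(D)}(\mathbf Q)$ both have positive rank for at least one $D$. This depends only on the isogeny classes. Let $C_t$ be the projective plane cubic $f_1(x_1)=t^2f_2(x_2)$. It is smooth for all but finitely many $t$, and its affine part lies on $X$ via $z=tf_2(x_2)$.

**Lemma 4.** (i) *Suppose that an irreducible curve on $X$, on which $x_1$ and $x_2$ are non-constant, has infinitely many rational points. Then $E_1$ and $E_2$ are linked.*

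(ii) *Theorem 1 holds for linked curves.*

*Proof.* A point of $X(\mathbf Q)$ with $z\ne0$ gives points on $E_1^{(D)}$ and $E_2^{(D)}$, where $D$ is the squarefree part of $f_1(x_1)$. Torsion points of $E_i(\bar{\mathbf Q})$ have bounded height, so only finitely many have rational $x$-coordinate. This proves (i).

If the curves are linked, the image of $E_1^{(D)}(\mathbf Q)\times E_2^{(D)}(\mathbf Q)$ is Zariski dense in $X$. Let $H$ be a line section of $C_t$. As $t$ varies, the points $P\in C_t$ for which the class $3P-H$ has order at most $12$ lie in a proper closed subset of $X$. By Mazur's torsion theorem, some smooth $C_t$ therefore has infinitely many rational points. The function $f_1(x_1)$ has nine simple zeros on $C_t$, so each double cover $Dy^2=f_1(x_1)$ of $C_t$ has genus greater than $1$. By Faltings' theorem, the points of $C_t(\mathbf Q)$ give infinitely many $D$. □

**Proposition 5.** *The curves are linked in each of the following cases:*

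(i) *their $j$-invariants are not both $0$ and not both $1728$,*

(ii) *$f_1=x^3+ax$, $f_2=x^3+bx$, and $a$ or $b$ is a square,*

(iii) *$f_1=x^3+a$, $f_2=x^3+b$, and one of $a,b,4a,4b,ab$ is a cube,*

(iv) *$f_1=x^3+a$, $f_2=x^3+b$, $ab$ is a square, and $ab/4$ is a cube.*

*Proof.* Case (i) is the theorem of [14]. If $f_i=x^3+a_ix+b_i$, apply Lemma 4(i) to the curve
$$x_1=\frac{b_2-b_1u^6}{a_1u^6-a_2u^2},\qquad x_2=u^2x_1,$$
on which $f_2(x_2)=u^6f_1(x_1)$.

In case (ii), one of the curves is isogenous to a curve with $j=287496$. If one of $a,b,4a,4b$ is a cube in (iii), one of the curves is isogenous to a curve with $j=54000$ or $j=-12288000$. So (i) applies. If $ab=c^3$, use the curve $x_1=bu^2$, $x_2=c/x_1$.

In case (iv) we use a genus two curve with two maps of degree three, as in [13]. Write $ab=4c^3$ and put $\xi=u^3/b$, $x_1=-3cu^2/(b(\xi+1))$, $x_2=-3u/(4\xi+1)$. Then
$$f_1(x_1)=\frac{a(\xi-2)^2(4\xi+1)}{4(\xi+1)^3},\qquad f_2(x_2)=\frac{b(8\xi-1)^2(\xi+1)}{(4\xi+1)^3},$$
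and the product is a square. □

**Theorem 3** ([19]). *Let $E$ be an elliptic curve over $\mathbf Q$ and let $p$ be any prime. If $\operatorname{Sel}_{p^\infty}(E)$ has corank $1$, then $E(\mathbf Q)$ has rank $1$.*

Suppose $E(\mathbf Q)[p]\cong\mathbf Z/p$, and let $\psi:E\to E'$ be the isogeny with this kernel. Let $S$ and $S'$ be the Selmer groups that contain $E(\mathbf Q)/\hat\psi E'(\mathbf Q)$ and $E'(\mathbf Q)/\psi E(\mathbf Q)$, respectively. Their local conditions are orthogonal complements under local duality. There is an exact sequence
$$E'(\mathbf Q)[\hat\psi]\to S'\to\operatorname{Sel}_p(E)\to S.$$
The image of the last map is the kernel of the Cassels–Tate pairing on $S$, which is alternating [3], [5].

**Lemma 6.** *Suppose that $E'(\mathbf Q)[\hat\psi]$ maps onto $S'$, and that the kernel of the pairing on $S$ has dimension $2$. Then $E(\mathbf Q)$ has rank $1$ and maps onto this kernel.*

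*Proof.* The group $\operatorname{Sel}_p(E)$ is isomorphic to the kernel. Torsion accounts for one dimension, so $\operatorname{Sel}_{p^\infty}(E)[p]$ has dimension $1$. The quotient of $\operatorname{Sel}_{p^\infty}(E)$ by its divisible part has a non-degenerate alternating pairing, so the corank is $1$. By Theorem 3, $E(\mathbf Q)/pE(\mathbf Q)$ has dimension $2$, and hence equals $\operatorname{Sel}_p(E)$. □

## 3. Relating local points to prime points

Let $\Delta\in\mathbf Q^\times$ be negative or a square, and let $F=\mathbf Q[\sqrt\Delta]$. When $\Delta$ is a square, this means $F=\mathbf Q\times\mathbf Q$. Let $Y$ be the variety
$$p_0p_1p_2+q\sqrt\Delta=\pi_1\pi_2,$$
where the $p_i$ and $q$ are non-zero scalars and the $\pi_j$ are invertible elements of $F$. Put
$$r=p_0p_1p_2,\qquad n=r^2-\Delta q^2.$$
The *factors* of a point of $Y$ are $p_0,p_1,p_2,q$, together with the norms of $\pi_1,\pi_2$ if $F$ is a field, or their four coordinates if not. Let $I$ be the set of these six or eight functions on $Y$.

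A *frame* is a finite set $\Sigma$ of primes, containing $2$, $3$ and the primes that occur in $\Delta$, together with a point of $Y(\mathbf Q_v)$ for each $v\in\Sigma$. A *prime point* is a point of $Y(\mathbf Q)$ at which each factor $\iota\in I$ is a positive $\Sigma$-unit times a prime $\ell_\iota\notin\Sigma$, these primes being distinct. For prime points close to a frame, the frame determines the $\ell_\iota$ modulo any fixed integer composed of primes of $\Sigma$.

Let $G$ be a finite abelian group. Call a function $h$ from the primes to $G$ *equidistributed* if there is $c>0$ such that for every character $\xi\ne1$ of $G$,
$$\sum_{\substack{p\le x,\ p\equiv2\ (3)\\ p\equiv u\ (k)}}\xi(h(p))\ll x\exp(-c\sqrt{\log x}),\tag{1}$$
uniformly in $u$ and in $k\le\exp(\sqrt{\log x})$.

**Proposition 7.** (i) *Arbitrarily close to any frame there are prime points with all the $\ell_\iota$ arbitrarily large.*

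(ii) *Let $h_\iota$, for $\iota\in I$, be functions from the primes to $G$. Suppose that $h_{p_1}$ is equidistributed and that the frame prescribes $\ell_{p_1}\equiv2\pmod 3$. Then in* (i) *we can also prescribe the value of $\sum_\iota h_\iota(\ell_\iota)$.*

Write $e(x)=e^{2\pi ix}$, let $\{x\}\in(-\frac12,\frac12]$ be the fractional part, and put $\|x\|=|\{x\}|$. We quote three results.

(A) Let $N'$ be prime, and let $g$ be a function on $\mathbf Z/N'$ with $|g|\le1$ and Gowers norm $\|g\|_{U^3}\ge\delta$, where $\delta<1/10$. Then there are $d\le(\log\frac1\delta)^{O(1)}$, a map $v(n)=(\{\xi_in/N'\})_{i\le d}$ with $\xi_i\in\mathbf Z/N'$, and a real polynomial $\Phi$ of degree at most $2$, such that
$$\Big|\sum_n g(n)e(\Phi(v(n)))\Big|\ge N'\exp\big(-(\log\tfrac1\delta)^{O(1)}\big).$$
This is Theorem 10.9 of [7] with the bounds that follow from [21]. See also [16].

(B) Let $\theta_Z$ equal $\log p$ at primes $p\le Z$, and $0$ elsewhere. Put $Q=\exp((\log Z)^{1/10})$. Let $\tilde\theta_Z$ equal $\prod_{p\le Q}(1-1/p)^{-1}$ at the integers in $[1,Z]$ with no prime factor $\le Q$, and $0$ elsewhere. Then $\|\theta_Z-\tilde\theta_Z\|_{U^3[Z]}\ll_B(\log Z)^{-B}$ for every $B$ (see §5 of [15], together with [24]).

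(C) Fix a fractional ideal $\mathfrak a$ of a number field of degree $\nu$. Count the $\pi$ for which $\pi\mathfrak a^{-1}$ is prime, with weight $\log\mathrm N(\pi\mathfrak a^{-1})$, in a convex subset of a ball of radius $Z$ about $0$ and in a primitive class modulo $\mathfrak q\mathfrak a$. If $\mathrm N\mathfrak q\le\exp(c\sqrt{\log Z})$, the count is a positive constant times $\mathrm{vol}/\varphi(\mathfrak q)$, plus the usual term from a possible Siegel zero, plus $O(Z^\nu\exp(-c\sqrt{\log Z}))$. This is Mitsui's theorem as refined in [12].

Let $N$ be large, let $\mathcal L=\log N$, and let $N'\asymp N$ be a prime exceeding a sufficiently large multiple of $N$. Call a function on $[1,4N]$ *negligible* if it is $O(\mathcal L^3)$ and its $U^3$ norm on $\mathbf Z/N'$ is $O_B(\mathcal L^{-B})$ for every $B$. The next lemma is a variant of the Type II argument of [8].

**Lemma 8.** *Let $P=\exp(\mathcal L^{1/9})$. Let $\alpha$ and $\beta$ be bounded by $1$, with $\alpha$ supported on the primes in $(P,2P]$ and $\beta$ on $[1,2N/P]$. Suppose that the Dirichlet convolution $g=\alpha*\beta$ satisfies*
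$$\sup_\vartheta\Big|\sum_n g(n)e(\vartheta n)\Big|\ll N\exp(-\mathcal L^{1/8}/3).\tag{2}$$
*Then $g$ is negligible.*

*Proof.* We have $|g|\le\mathcal L$. Suppose $\|g\|_{U^3}\ge\mathcal L^{-B}$. Let $K$ denote a quantity of size $\exp((\log\mathcal L)^{O(1)})$, which may change from line to line. By (A),
$$\Big|\sum_{a,b}\alpha(a)\beta(b)e(\Phi(v(ab)))\Big|\ge N/K,\tag{3}$$
with $d\le(\log\mathcal L)^{O(1)}$. We may assume that $\xi_1=1$ and that no $\xi_i$ is zero. Let $\Phi_2$ be the quadratic part of $\Phi$. Call $n$ *marginal* if $|v(n)|_\infty>\frac12-\frac3P$. There are $O(dN/P)$ marginal $n$, so they may be ignored in (3).

Suppose $|v(h)|_\infty\le P^{-3}$, so that we may take $|h|\le N'P^{-3}$. Put $\vartheta=\Phi_2(v(h))$. In (3), replace $b$ by $b+mh$ and average over $1\le m\le P$. If $n=ab+amh$ is not marginal, then $v(n)=v(ab)+am\,v(h)$. Hence for some $b$ and some real numbers $\lambda_a$,
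$$\sum_{P<a\le2P}\Big|\sum_{m\le P}\beta(b+mh)\,e(\lambda_am+\vartheta a^2m^2)\Big|\ge P^2/K.$$
Differencing twice in $m$ removes $\lambda_a$, and gives
$$\sum_{|m_1|,|m_2|\le P}\Big|\sum_{P<a\le 2P}e(2\vartheta m_1m_2a^2)\Big|\ge P^3/K.$$
Differencing in $a$ now shows that $\|4\vartheta m_1m_2m_3\|\le K/P$ for at least $P^3/K$ triples with $|m_i|\le P$. By the mean square bound for the ternary divisor function, these triples have at least $P^3/K$ distinct products. Vinogradov's lemma (Appendix A of [8]) then gives $k\le K$ with $\|k\vartheta\|\le KP^{-4}$. So $\Phi_2(v(h))$ is within $KP^{-4}$ of a rational number $\rho(h)$ of denominator at most $K$.

The Bohr set $|v|_\infty\le P^{-4}$ contains a progression $U_0=\{\sum x_ih_i:0\le x_i\le L_i\}$ of rank at most $d$ and size at least $(2dP^4)^{-d}N'$ (Proposition 4.23 of [25]). On the box $0\le x_i\le2L_i$, the map $v$ is linear in $x$. The third differences of $\rho$ there are $O(KP^{-4})$ and have denominators at most $K^8$, so they vanish. By Newton's formula, the values of $\rho$ on the box have a common denominator $k_0\le K^{(d+1)^2}$.

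Put $U=k_0U_0$. For $u\in U+U$, both $|v(u)|_\infty$ and $\|\Phi_2(v(u))\|$ are at most $P^{-3}$. So for non-marginal $n$ and $u,u'\in U$,
$$e(\Phi(v(n+u+u')))=e(\Phi(v(n)))\,\phi_n(u)\phi_n(u')+O(P^{-3}),$$
where $|\phi_n|=1$. By Parseval's identity, $\sum_{u,u'}g(n+u+u')\phi_n(u)\phi_n(u')$ is bounded by $|U|$ times the supremum in (2). Averaging (3) over the shifts $u+u'$, we find that this supremum is at least $|U|/K\ge N\exp(-\mathcal L^{1/9+o(1)})$. This contradicts (2). □

*Proof of Proposition 7.* Closeness to the frame is ensured by requiring $\pi_j\in\pi_j^0+M\mathfrak a_j$ for $j=1,2$, and $\ell_{p_i}\equiv u_i\pmod M$ for $i=0,1$. Here $M$ is a high power of $\prod_{v\in\Sigma}v$, the fractional ideals $\mathfrak a_j$ are supported above $\Sigma$, and all four classes are primitive. The equation of $Y$ then makes $p_2$ and $q$ close to the frame as well. There are fixed positive $\Sigma$-units $\kappa,\kappa'$ such that
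$$\pi_1\pi_2=\kappa x+\kappa'y\sqrt\Delta$$
with $x$ and $y$ integers prime to $M$. We need $x=\ell_{p_0}\ell_{p_1}\ell_{p_2}$ and $y=\ell_q$.

Fix small closed boxes $\Omega_1,\Omega_2\subset F\otimes\mathbf R$ on whose product $0<x,y<1$. If $F=\mathbf Q\times\mathbf Q$, take them in the positive quadrant, away from the lines on which the two primes of $\pi_j$ would be equal. Put
$$A=\mathcal L^{20},\qquad P_0=\exp(\mathcal L^{1/9}),\qquad P_1=\exp(\mathcal L^{2/5}),\qquad Z=N/(P_0P_1).$$
Let $\pi_1\in A\Omega_1$ and $\pi_2\in(N/A)\Omega_2$ run over the elements of their classes whose factors are $\Sigma$-units times primes. For weights $\omega_1,\omega_2$ bounded by $1$, define
$$\mathcal S(g,g')=\sum_{\pi_1,\pi_2}\omega_1(\pi_1)\omega_2(\pi_2)\,g(x)g'(y).$$
Let $\alpha_i$ be the indicator function of the primes in $(P_i,2P_i]$ that are $\equiv u_i\pmod M$. Each non-zero term of $\mathcal S(\alpha_0*\alpha_1*\theta_Z,\theta_N)$ gives a prime point. Its primes tend to infinity with $N$, and they are distinct by their sizes and the choice of the boxes.

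*Step 1. If $g,g'=O(\mathcal L^3)$ are supported on $[1,4N]$ and one of them is negligible, then $\mathcal S(g,g')\ll N^2\mathcal L^{-10}$.*

Apply Cauchy's inequality in $\pi_2$, and extend the sum to all points of its lattice coset in a coordinate box of side $O(N/A)$. This gives
$$|\mathcal S|^2\ll\frac{N^2}{A^2}\sum_{\pi_1,\pi_1'}\Big|\sum_{\pi_2}g(x)g'(y)\overline{g(x')g'(y')}\Big|,$$
where $x',y'$ belong to $\pi_1'\pi_2$. The four linear forms $x,y,x',y'$ in $\pi_2$ are pairwise independent unless $\pi_1'/\pi_1\in\mathbf Q\cup\mathbf Q\sqrt\Delta$. By unique factorization of ideals, this happens for $O(1)$ values of $\pi_1'$ for each $\pi_1$. Those pairs contribute $O(N^4\mathcal L^{12}/A^2)$.

For the other pairs, the forms have coefficients $O(A)$, so they remain pairwise independent modulo $N'$. Expand the indicator of the box in additive characters modulo $N'$, at a cost $O(\mathcal L^2)$, and absorb the characters into $g$ and $g'$. The generalized von Neumann inequality for four forms bounds the inner sum by $N^2\mathcal L^{O(1)}\min(\|g\|_{U^3},\|g'\|_{U^3})$. This proves the claim.

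*Step 2. The main term.* Take $\omega_1=1$, and let $\omega_2$ be $\mathcal L^{-2}$ times the product of the logarithms of the primes of $\pi_2$. If $F=\mathbf Q\times\mathbf Q$, we apply (C) to each coordinate.

By the Landau–Page theorem, there are arbitrarily large $N$ for which no real character of conductor norm at most $\exp(\sqrt{\mathcal L})$ has a real zero beyond $1-c/\sqrt{\mathcal L}$. (As in [17], given an exceptional zero, increase $N$ until that zero is near the edge of the region in which it is unique.) We take such an $N$, so that the Siegel term in (C) is absorbed by the error.

Fix $\pi_1$, $\ell_{p_0}$ and $\ell_{p_1}$. Let $w\notin\Sigma$ be prime, and put $\chi(w)=(\frac\Delta w)$. If $w$ does not divide the norm of $\pi_1$, then each of the disjoint conditions $w\mid x$ and $w\mid y$ holds for a proportion $1/(w-\chi(w))$ of the primitive classes of $\pi_2$ modulo $w$. Otherwise neither holds for any primitive class.

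Impose $\ell_{p_0}\ell_{p_1}\mid x$, and sift $xy$ by the primes up to $\exp(\mathcal L^{1/10})$, using the fundamental lemma with level $\exp(\mathcal L^{1/5})$. All moduli are at most $\exp(2\mathcal L^{2/5})$, so by (C) the remainders total $O((N/A)^2\exp(-c\sqrt{\mathcal L}))$. The sifted sum is therefore
$$\gg (N/A)^2\mathcal L^{-11/5}/(P_0P_1).$$
There are $\gg A^2/(\log A)^2$ choices of $\pi_1$, and $\gg P_i/\log P_i$ choices of $\ell_{p_i}$. Hence
$$\mathcal S(\alpha_0*\alpha_1*\tilde\theta_Z,\ \tilde\theta_N)\gg N^2\mathcal L^{-3}.\tag{4}$$

*Step 3. Proof of* (i). By (B), $\theta_N-\tilde\theta_N$ is negligible. We claim that $g=\alpha*\beta$ is also negligible, where $\alpha=\alpha_0*\alpha_1$ and $\beta=\theta_Z-\tilde\theta_Z$. We have
$$\|g\|_{U^3}^8=\frac1{N'}\sum_{a,b}\alpha(a)\beta(b)\mathop{\mathbf E}_{\mathbf h\in(\mathbf Z/N')^3}\ \prod_{0\ne\epsilon\in\{0,1\}^3}g(ab+\epsilon\cdot\mathbf h).$$
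Replace $\mathbf h$ by $\mathbf h+a\mathbf k$ and average over $\mathbf k\in[1,Z]^3$. For fixed $a$ and $\mathbf h$, the factor indexed by $\epsilon$ becomes a function of $b+\epsilon\cdot\mathbf k$. After Fourier expansion of the cutoff on $\mathbf k$, the Gowers–Cauchy–Schwarz inequality bounds the sum over $b$ by $Z\mathcal L^{O(1)}\|\beta\|_{U^3[Z]}$. The claim follows from (B).

By Step 1, (4) remains true with $\theta$ in place of $\tilde\theta$. This proves (i).

*Step 4. Proof of* (ii). Detect the value of $\sum h_\iota(\ell_\iota)$ by the characters $\xi$ of $G$. This multiplies each weight by the corresponding functions $\xi\circ h_\iota$. By Steps 1 and 3, it suffices to show that for $\xi\ne1$ the twisted form of $\alpha_0*\alpha_1*\theta_Z$ is negligible. Let $\beta$ be the twisted form of $\mathcal L^{-2}\alpha_1*\theta_Z$, and put $W=N/P_0$ and $R=\exp(\mathcal L^{1/8})$. By Lemma 8, it suffices to prove
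$$\sum_b\beta(b)e(\vartheta b)\ll WR^{-1/3}\qquad\text{for all }\vartheta.$$
Choose a reduced fraction $u/k$ with $k\le W/R$ and $|\vartheta-u/k|\le R/(kW)$. If $k>R$, Vinogradov's bound for bilinear sums (Chapter 13 of [11]) gives $O(WR^{-1/2}\mathcal L^{O(1)})$. If $k\le R$, fix $\ell_{p_2}$ and split $\ell_{p_1}$ into classes modulo $kM$. Then (1) and partial summation give $O(WR^2\exp(-c\mathcal L^{1/5}))$. □

## 4. Relating prime points to twists when $j=1728$

**Proposition 9.** *Any two elliptic curves over $\mathbf Q$ with $j=1728$ are linked.*

*Proof.* Let $f_1=x^3+ax$ and $f_2=x^3+bx$. There is an isogeny that replaces $a$ by $-4a$, and similarly for $b$. So by Proposition 5 we may assume that $a$ and $b$ are positive integers and are not squares. Take $\Delta=-a$ and $D=rqn$. Then $E_1^{(D)}$ has a point with $x=r/q$. At a prime point with large primes, it has infinite order.

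Let $E$ be $y^2=x^3+bD^2x$, which is isomorphic to $E_2^{(D)}$. The group $S\subset\mathbf Q^\times/\mathbf Q^{\times2}$ is defined by local conditions $W_v$, the images of $E(\mathbf Q_v)$ under $x$, and $S'$ is defined by the $W_v^\perp$. The points of order two give $b\in S$ and $-b\in S'$. If $w\nmid2b$ and $\operatorname{ord}_wD=1$, then $W_w$ is generated by the images of the points of order two. We use three types of such primes:

- type 0: $w\equiv1\pmod4$ and $(\frac bw)=-1$, where $W_w$ is the group of unit classes, as at a good prime;
- type I: $w\equiv3\pmod4$ and $(\frac bw)=1$, where $W_w=1$;
- type II: $w\equiv3\pmod4$ and $(\frac bw)=-1$, where $W_w^\perp=1$.

By Poitou–Tate duality, replacing the unit condition at $w$ by the type I condition has the following effect. If some element of $S$ is a non-square at $w$, then $S$ loses a dimension and $S'$ is unchanged. Otherwise $S$ is unchanged and $S'$ gains one generator, of odd valuation at $w$. For type II the roles of $S$ and $S'$ are exchanged.

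Let $\Sigma_0$ contain the primes dividing $6ab$, and enough others to make the ring of $\Sigma_0$-integers of $F$ principal. At $v\in\Sigma_0$, let $p_0=p_1=p_2$ be a fixed prime of type 0 outside $\Sigma_0$. Take $q$ so small that $n$ is a unit congruent to $r^2$ modulo $4b$. We adjoin further primes $w$, always with $p_i=1$ and $q=w$ at $w$. At each stage let $S$ and $S'$ be the groups defined by the resulting conditions on $\Sigma\cup\{\infty\}$ and the unit condition elsewhere.

Since $-1$ lies in neither $\langle b\rangle$ nor $\langle-b\rangle$, Dirichlet's theorem provides primes of type I that reduce $S$ to $\langle b\rangle$, and then primes of type II that reduce $S'$ to $\langle-b\rangle$. One more prime of type I gives
$$S=\langle b\rangle,\qquad S'=\langle-b,e\rangle,$$
where $e$ has odd valuation at that prime. Changing the sign of $q$ and adjoining a prime of type 0 affect neither group. By these two moves we can arrange that $\ell_q$ will have type 0.

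We have $-1,e\notin\langle-a,-b\rangle$. So there is a prime $\ell\notin\Sigma$ of type II, split in $F$, with $(\frac e\ell)=-1$. At every $v\in\Sigma$, let $\pi_1$ be a fixed $\Sigma_0$-integer generating a prime above $\ell$, and let $\pi_2=(r+q\sqrt\Delta)/\pi_1$. This completes a frame.

Take a prime point close to it. The primes of $p_0,p_1,p_2,q$ have type 0. The prime $\ell_1$ of $\pi_1$ has type II and $(\frac e{\ell_1})=-1$, so it reduces $S'$ to $\langle-b\rangle$. The prime $\ell_2$ of $\pi_2$ satisfies $\ell_1\ell_2=n\equiv r^2\pmod{4b}$. So it also has type II, and it raises $\dim S$ to $2$. The pairing on $S$ is alternating and has $b$ in its kernel, so it is zero. By Lemma 6, $E$ has rank $1$. □

## 5. Relating prime points to Selmer groups when $j=0$

Let $f_1=x^3+a$ and $f_2=x^3+b$ with $a,b\in\mathbf Z$, and put $\Delta=b/a$. There is an isogeny that replaces $b$ by $-27b$. So by Proposition 5 we may assume the following:

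- none of $a,b,4a,4b,ab$ is a cube;
- either $\Delta<0$ and $F\neq\mathbf Q(\sqrt{-3})$, or $\Delta$ is a square and $ab/4$ is not a cube.

Put $t=q/r$ and $m=ar^2q^2n$. Then $C_t$ is $r^2x_1^3-q^2x_2^3+an=0$. Let $E$ be the curve
$$y^2+my=x^3,$$
on which $(0,0)$ has order $3$. The group $S\subset\mathbf Q^\times/\mathbf Q^{\times3}$ is defined by local conditions $W_v$, the images of $E(\mathbf Q_v)$ under $y$. The torsion point $(0,-m)$ gives $m\in S$.

The map $(x_1,x_2)\mapsto(r^2q^2x_1x_2,\ r^4q^2x_1^3)$ makes $C_t$ the covering of $E$ with class $t^2$. So $C_t$ has a rational point if and only if $t$ comes from $E(\mathbf Q)$.

If $v\ne3$, then $W_v$ is the group of unit classes when $3\mid\operatorname{ord}_vm$, and $W_v=\langle m\rangle$ otherwise. In the second case, if $v\equiv2\pmod3$, then $W_v$ is all of $\mathbf Q_v^\times/\mathbf Q_v^{\times3}$.

**Proposition 10.** *There are a frame, an even integer $k$, and primes $w_1,\dots,w_k\in\Sigma$ not dividing $6ab$, such that at every prime point close to the frame:*

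(i) *every $\ell_\iota$ is $\equiv2\pmod3$,*

(ii) *$S'=0$, and $m,t,w_1,\dots,w_k$ is a basis of $S$.*

*Moreover, $c\cup w_j=0$ in $H^2(\mathbf Q,\mu_3^{\otimes2})$ for all $j$ and all $c\in\{a,b,w_1,\dots,w_k\}$.*

*Proof.* Given a frame, let $V$ be the $\mathbf F_3$-vector space with basis $\Sigma\sqcup I$, written multiplicatively. We regard $m$ and $t$ as elements of $V$. Evaluation at the frame defines
$$\lambda:V\to\bigoplus_{v\in\Sigma}(\mathbf Q_v^\times/\mathbf Q_v^{\times3})/W_v.$$
Suppose (i) holds. At a nearby prime point, $V$ is the group of classes supported on $\Sigma$ and the $\ell_\iota$, and there is no condition at the $\ell_\iota$. So $S=\ker\lambda$. If $\lambda$ is surjective, reciprocity shows that a cubic character in $S'$ is trivial at every $v\in\Sigma$. It is then unramified everywhere, so $S'=0$. We build the frame in four steps.

*Step 1.* At the primes dividing $6ab$, choose points at which $t$ is a cube. For each factor $\iota$ whose prescribed residue is $1$ modulo $3$, adjoin a prime $w\equiv2\pmod3$ that splits in $F$, with a point at which $\iota$ has valuation $1$ and the other factors are units. Now (i) holds and $m,t\in\ker\lambda$. Call the present set and space $\Sigma_0$ and $V_0$.

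*Step 2.* Let $H$ be a subgroup of index at most $3$ in $\langle\Sigma_0\rangle\subset V_0$. Say that a prime $w\notin\Sigma_0$ has *type $H$* if $w\equiv1\pmod3$, $w$ splits in $F$, and the elements of $\langle\Sigma_0\rangle$ that are cubes at $w$ are exactly those of $H$. We claim that for each $d\in V_0\setminus\langle m,t\rangle$ there is an $H$ such that, for every $w$ of type $H$, some point of $Y(\mathbf Q_w)$ has $t\in W_w$ and $d\notin W_w$.

Consider points at which one factor has valuation $1$ and the others are units, so that $W_w=\langle m\rangle$. There are three kinds.

1. If $w\mid q$, then $m\equiv at^2$ modulo cubes, so $t\in W_w$ if and only if $a\in H$.
2. If $w\mid r$, then $m\equiv bt$ modulo cubes, so $t\in W_w$ if and only if $b\in H$.
3. If $w\mid n$, then $t^2\equiv a/b\pmod w$, so $t\in W_w$ if and only if $a/b\in H$.

Suppose the claim fails for $d$. At points of the first kind, with $H=\langle\Sigma_0\rangle$, the $p_i$ and $\pi_1$ are arbitrary units and $\pi_2\equiv r/\pi_1$. So $d$ must be an element of $\langle\Sigma_0\rangle$ times a monomial whose degree in $(r,q)$ is divisible by $3$. The monomial is in $r,q,n$ if $F$ is a field. Otherwise it is in $r$, $q$ and the two linear factors $n_\pm$ of $n$. Dividing by powers of $m$ and $t$, we may assume
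$$d=d_0(n_+/n_-)^h,\qquad d_0\in\langle\Sigma_0\rangle,$$
where $h=0$ if $F$ is a field.

At points of the first two kinds, $n_+/n_-\equiv\pm1$. Letting $H$ vary, we get $d_0\in\langle a\rangle\cap\langle b\rangle$. At a point of the third kind with $w\mid n_\pm$ and $t$ a cube, we have $n_\mp\equiv2r$, and hence $n_\pm/n_\mp\equiv m/(4a)$ modulo cubes. So $d_0(4a)^{h}$ and $d_0(4a)^{-h}$ both lie in $\langle a/b\rangle$. This also holds, with $h=0$, when $F$ is a field.

It follows that $d_0\in\langle a\rangle\cap\langle b\rangle\cap\langle a/b\rangle$, which is trivial because $ab$ is not a cube. Also $h=0$, because $4a\in\langle a/b\rangle$ would make one of $4a$, $4b$, $ab/4$ a cube. So $d\in\langle m,t\rangle$, a contradiction.

*Step 3.* List the elements of $V_0\setminus\langle m,t\rangle$ as $d_1,\dots,d_k$, and let $H_1,\dots,H_k$ be the corresponding subgroups. Note that $k$ is even. Choose primes $w_1,\dots,w_k$ successively, so that $w_i\equiv1$ modulo $9$ and modulo all primes chosen earlier (including those of $\Sigma_0$), and so that all those primes are cubes modulo $w_i$. At $w_i$ take $p_0=p_1=p_2=\pi_1=1$ and $q=w_i$. Then $W_{w_i}=\langle w_i\rangle$ contains the images of $V_0$ and of every $w_j$.

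Next choose distinct primes $w_i'$ of type $H_i$ such that every $w_j$ is a cube modulo $w_i'$, and $w_i'$ is a cube modulo $w_j$ exactly when $j\ne i$. These Chebotarev conditions are compatible, because an extension of $\mathbf Q(\mu_3)$ by cube roots of rational numbers contains no larger field abelian over $\mathbf Q$. At $w_i'$ take the point given by Step 2 for $d_i$.

Suppose $d\prod w_i^{e_i}\prod (w_i')^{e_i'}\in\ker\lambda$, with $d\in V_0$. The condition at $w_i$ gives $e_i'=0$. The condition at $w_i'$ then gives $d\ne d_i$. Conversely, $m$, $t$ and the $w_i$ satisfy all the conditions. So $\ker\lambda=\langle m,t,w_1,\dots,w_k\rangle$.

*Step 4.* Adjoining a prime $w\equiv2\pmod3$, with $p_i=\pi_1=1$ and $q=w^2$, preserves (i). It adds the generator $w$ to $V$ and leaves the target of $\lambda$ unchanged. By Dirichlet's theorem, such primes and $\Sigma$ generate the target. So if $\lambda$ is not surjective, we can choose $w$ to enlarge the image without changing the kernel. After finitely many repetitions we have (ii).

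Finally, $c\cup w_j$ vanishes locally everywhere. Indeed, $w_j$ is a cube at $\Sigma_0$ and at the other $w_i$, each $c\neq w_j$ is a cube at $w_j$, and both classes are unramified elsewhere. So $c\cup w_j=0$, by the Hasse principle for the Brauer group of $\mathbf Q(\mu_3)$. □

## 6. Relating the Cassels–Tate pairing to Frobenius elements

Keep the notation of §5, and put $w_0=b$. Identify $\mu_3^{\otimes2}$ with $\mathbf Z/3$, and denote a number and a fixed Kummer cocycle for it by the same letter. For $c\in\{a,w_0,\dots,w_k\}$ and $j\ge1$, Proposition 10 lets us choose a cochain $\gamma_{c,j}:G_{\mathbf Q}\to\mathbf Z/3$ with $\partial\gamma_{c,j}=c\cup w_j$. For large primes $p\equiv2\pmod3$, put
$$\gamma_{c,j}(p)=\gamma_{c,j}(\mathrm{Frob}_p^2).$$

Enlarge $\Sigma$ so that all these cochains are unramified outside it. At each new prime use a point whose factors are units. This does not affect Proposition 10.

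**Proposition 11.** *There are constants $\kappa_{ij},\kappa_j\in\mathbf Z/3$ and a sign $\varepsilon$ such that, at every prime point close to the frame, the Cassels–Tate pairing on $S$ satisfies*
$$\varepsilon\langle w_i,w_j\rangle=\kappa_{ij}+\sum_p\operatorname{ord}_p(m)\,\gamma_{w_i,j}(p),$$
$$\varepsilon\langle t,w_j\rangle=\kappa_j+\sum_p\big(\operatorname{ord}_p(rn)\,\gamma_{b,j}(p)-\operatorname{ord}_p(qn)\,\gamma_{a,j}(p)\big)$$
*for $i,j\geq1$, where $p$ runs over the primes $\ell_\iota$.*

*Proof.* First regard $t$ as a variable and put $z=\Delta t^2$. Dividing by $r^6$, we may take $m=at^2(1-z)$. Let $\Pi$ be the fundamental group of
$$\operatorname{Spec}\mathbf Z[\Sigma^{-1},t,t^{-1},(1-z)^{-1}].$$
The curve $y^2+y=x^3$ has $3$-torsion $\mathbf Z/3\oplus\mu_3$, and $E$ is its cubic twist by $m$. So we can write $E[3]=\mathbf Z/3\times\mu_3$, with $\sigma\in\Pi$ acting by $(x,y)\mapsto(x+m(\sigma)\otimes\sigma y,\ \sigma y)$.

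The unit $1-z$ is the norm of $1-z^{1/3}$, so $(1-z)\cup z=0$ in $H^2(\Pi,\mathbf Z/3)$. Hence $(1-z)\cup t=(1-z)\cup\Delta$. Since $t\cup t=0$, we get
$$m\cup t=(1-z)\cup b-\big(t(1-z)\big)\cup a.\tag{5}$$
So for $d=t$, and trivially for $d=w_i$, there is an identity of cochains on $\Pi$,
$$m\cup d=\sum_\nu u_\nu\cup c_\nu+\partial\eta,$$
where the $u_\nu$ are units and the $c_\nu$ are among $a,w_0,\dots,w_k$. Put
$$\beta=\eta\cup w_j-\sum_\nu u_\nu\cup\gamma_{c_\nu,j}.$$
Then $\partial\beta=m\cup d\cup w_j$.

A prime point gives a map $G_{\mathbf Q}\to\Pi$, along which we pull back all cochains. The lift $(0,d)$ of $d$ to $E[3]$ has coboundary $m\cup d$. For each $v$, choose a lift of $d$ to a local cocycle $(-x_v,d)$ that comes from $E(\mathbf Q_v)$, so that $\partial x_v=m\cup d$. The cochain definition of the pairing ([5], [18]) gives, up to a fixed sign,
$$\langle d,w_j\rangle=\sum_v\operatorname{inv}_v(x_v\cup w_j-\beta).\tag{6}$$

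The real place contributes nothing. At a prime outside $\Sigma$ and the $\ell_\iota$, every cochain is unramified, so the term is again zero.

Let $v\in\Sigma$. Let $\tilde\Pi$ be the extension of $\Pi$ by $\mathbf Z/3$ whose second coordinate $x$ satisfies $\partial x=m\cup d$. Then $x\cup w_j-\beta$ is a $2$-cocycle on a finite quotient of $\tilde\Pi$. The term at $v$ is the invariant of its pullback along the map $G_{\mathbf Q_v}\to\tilde\Pi$ given by $x_v$, so it is unchanged by conjugating that map. By Krasner's lemma, nearby values of $t$ give conjugate maps from $G_{\mathbf Q_v}$ to any fixed finite quotient of $\Pi$. The resulting identification of the modules $E[3]$ comes from an isomorphism of the curves over $\mathbf Q_v$, given by the cube root near $1$ of the ratio of the values of $m$. It therefore preserves the condition on $x_v$. So the term at $v$ is constant near the frame.

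Let $p$ be one of the $\ell_\iota$. Since $p\equiv2\pmod3$, we have $w_j=\partial\zeta$ on $G_{\mathbf Q_p}$ for some $\zeta\in\mu_3$. Adding the coboundary of $(x_p-\eta)\cup\zeta$ turns the cocycle in (6) into
$$\sum_\nu u_\nu\cup\chi_\nu,\qquad\chi_\nu=\gamma_{c_\nu,j}+c_\nu\cup\zeta.$$
Each $\chi_\nu$ is an unramified character. As $\mathrm{Frob}_p$ inverts $\mu_3$, we have $c_\nu(\mathrm{Frob}_p^2)=0$, and so $\chi_\nu(\mathrm{Frob}_p)=-\gamma_{c_\nu,j}(p)$. Up to a fixed sign, the term at $p$ is therefore $\sum_\nu\operatorname{ord}_p(u_\nu)\gamma_{c_\nu,j}(p)$. Modulo cubes, $1-z\equiv rn$ and $t(1-z)\equiv qn$. The proposition now follows from (5). □

**Lemma 12.** *The function $p\mapsto(\gamma_{w_i,j}(p))_{0\le i<j\le k}$ is equidistributed.*

*Proof.* Let $G$ be the group in which this function takes values. The map
$$\sigma\mapsto\big(\sigma|_{\mu_3},\ (w_i(\sigma))_i,\ (\gamma_{w_i,j}(\sigma))_{i<j}\big)$$
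is a homomorphism from $G_{\mathbf Q}$ to a central extension of $\mu_3^{k+1}\rtimes\{\pm1\}$ by $G$. Let $\mathcal G$ be its image. If $\sigma$ and $\tau$ fix $\mu_3$, their commutator has coordinates $\pm(w_i(\sigma)w_j(\tau)-w_j(\sigma)w_i(\tau))$. Since $w_0,\dots,w_k$ are independent modulo cubes, $G\subset[\mathcal G,\mathcal G]$.

Let $\xi\ne1$ be a character of $G$. If $\sigma\in\mathcal G$ inverts $\mu_3$, then $\sigma^2\in G$. Put $\Psi(\sigma)=\xi(\sigma^2)$ for such $\sigma$, and $\Psi(\sigma)=0$ otherwise. Then $\Psi$ is a class function, and $\Psi(g\sigma)=\xi(g)^2\Psi(\sigma)$ for $g\in G$. So $\Psi$ is a linear combination of irreducible characters $\rho$ on which $G$ acts by $\xi^2$.

The group $\mathcal G$ is supersolvable, so each $\rho$ is induced from a Hecke character of a fixed number field. The same is true of $\rho\otimes\chi$ for any Dirichlet character $\chi$. This character takes non-real values on the commutator subgroup of $G_{\mathbf Q}$, so the inducing Hecke character is not real. Its $L$-function therefore has no pole and no Siegel zero. The prime ideal theorem (Theorems 5.13 and 5.35 of [11]) gives (1). □

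**Corollary 13.** *Any two elliptic curves over $\mathbf Q$ with $j=0$ are linked.*

*Proof.* By Proposition 11, the vector formed by the $\langle t,w_j\rangle$ and the $\langle w_i,w_j\rangle$ with $1\le i<j$ is a constant plus $\sum_\iota h_\iota(\ell_\iota)$, for certain functions $h_\iota$. At $p=\ell_{p_1}$, the valuations of $m$, $rn$ and $qn$ are $2$, $1$ and $0$. So $h_{p_1}$ is the function of Lemma 12 followed by an automorphism of $G$, and it is equidistributed.

Since $k$ is even, Proposition 7(ii) gives a prime point at which the pairing is non-degenerate on the span of $w_1,\dots,w_k$, and $\langle t,w_j\rangle=0$ for all $j$. The class $m$ comes from a rational point, so it lies in the kernel. The kernel is therefore spanned by $m$ and $t$.

By Lemma 6, $E(\mathbf Q)$ has rank $1$ and $t$ comes from $E(\mathbf Q)$. So $C_t$ has a rational point and is isogenous to $E$. Hence $C_t(\mathbf Q)$ is infinite, and Lemma 4(i) applies. □

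Proposition 5(i), Proposition 9 and Corollary 13 show that every pair is linked. Theorem 1 follows by Lemma 4(ii).

## 7. Additional remarks

**Remark 14.** In the two exceptional cases, the rational points are also dense in the real topology on the part of $X$ where $z\ne0$. Replacing $D$ by $-3D$ when $j=0$, or by $-D$ when $j=1728$, preserves both ranks, so both signs of $D$ occur. For such $D$, the group $E_i^{(D)}(\mathbf Q)$ is dense in $E_i^{(D)}(\mathbf R)$, because a second real component, if there is one, contains $(0,0)$. For Mazur's conjecture on these surfaces see [9] and [14].

**Remark 15.** Theorem 3 is used only in Lemma 6, with $p=2$ for curves with $j=1728$ and with $p=3$ for curves with $j=0$. Finiteness of the corresponding primary parts of their Tate–Shafarevich groups would serve equally well.

**Remark 16.** The three factors of $r$ have separate roles. The prime of $p_0$ supplies the bilinear structure in Lemma 8, that of $p_1$ carries the Frobenius condition, and that of $p_2$ is large enough for (B) to apply. No equidistribution is required of the other primes.

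**Remark 17.** Our argument gives no bound for the least $D$. It does not treat three curves at once, or base fields other than $\mathbf Q$.
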